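# Quantum invariants classify flat braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheng, Tian and Yuan construct an invariant of plane curves by replacing each double point with an average of two knot crossings. This substitution is a special case of Drinfeld's unitarized braiding, which applies to multiple points of any order. We prove that for braid-like diagrams it loses no information: the cactus group embeds in the completed group algebra of the braid group, and it acts faithfully on tensor products of quantum $\mathfrak{sl}_2$-modules. Consequently $\pi_1(\overline{M}_{0,n+1}(\mathbb R))$ is residually torsion-free nilpotent and bi-orderable. We also determine all relations among rational powers of Dehn twists on a surface with one boundary component, of any genus.

## 1. Introduction

### The question

Let $B_n$ be the braid group and put $v=e^\hbar$. Let $H_n$ be the Hecke algebra over $\mathbb Q[[\hbar]]$, with relations $\sigma_i-\sigma_i^{-1}=v-v^{-1}$. The invariant $B(L)$ of [CTY], which extends Arnold's strangeness, replaces a double point by
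$$\frac{\sigma_i+\sigma_i^{-1}}{v+v^{-1}}=\sigma_i(\sigma_i^2)^{-1/2}\in H_n .$$
Their variable is $h=-(v-v^{-1})^2/(v+v^{-1})^2$. The right side is Drinfeld's unitarized braiding [D2]. It makes sense for any quantum group and for points of any multiplicity. The authors of [CTY] propose using other link invariants in the same way. The basic question about such constructions is how much of a flat diagram they remember. We answer it for braid-like diagrams.

Flat braids with arbitrary multiple points form the **cactus group** $J_n$. It has a generator $s_I$ for each interval $I\subset\{1,\dots,n\}$ with $|I|\ge2$, in which the strands of $I$ pass through one point. The relations are
$$s_I^2=1,\qquad s_Is_K=s_Ks_I\ \ (I\cap K=\emptyset),\qquad s_Is_K=s_{K'}s_I\ \ (K\subset I),$$
where $K'$ is the reflection of $K$ in $I$. Generic flat braids modulo self-tangency moves form a subgroup [BCL]. The kernel $PJ_n$ of $J_n\to S_n$ is the fundamental group of the real Deligne–Mumford space $\overline M_{0,n+1}(\mathbb R)$ [DJS, HK].

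Let $\mathfrak j=\ker(\mathbb QB_n\to\mathbb QS_n)$ and $\widehat{\mathbb QB_n}=\varprojlim\mathbb QB_n/\mathfrak j^m$. The continuous linear functionals on this algebra are the Vassiliev invariants of braids. Let $\Delta_I\in B_n$ be the half twist on $I$. Drinfeld's construction gives a homomorphism [EHKR]
$$\xi:J_n\to\widehat{\mathbb QB_n}^{\times},\qquad \xi(s_I)=(\Delta_I^2)^{-1/2}\Delta_I,$$
where the inverse square root is the binomial series. The cactus relations hold because $\Delta_I\Delta_K\Delta_I^{-1}=\Delta_{K'}$. Through $\xi$, the group $J_n$ acts on the $n$-th tensor power of any finite-rank module over a quantum group. Our question is whether these representations are faithful.

### Previous results

For ordinary braids, Vassiliev invariants and cabled HOMFLY-PT invariants are complete; see Bar-Natan [BN]. For cactus groups the best previous results are the following.

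* Etingof, Henriques, Kamnitzer and Rains [EHKR] conjectured that $PJ_n$ is residually nilpotent. Mostovoy [Mo] proved this by an argument in characteristic 2. He also proved that a subgroup of index $2^{2^n-n(n+1)/2-1}$ is residually torsion-free nilpotent.
* Khoroshkin and Willwacher [KW] proved that $\xi$ induces an embedding of Malcev Lie algebras.

These results do not give injectivity of $\xi$, because they do not show that $PJ_n$ embeds in its own Malcev completion. For comparison, the Klein bottle group is torsion-free, is residually nilpotent and contains $\mathbb Z^2$ with index two, but it does not embed in its Malcev completion.

### New results

Let $V_d$ be the standard $U_\hbar(\mathfrak{sl}_2)$-module of rank $d+1$.

**Theorem 1.** *Let $n\ge2$ and $1\neq g\in J_n$.*

*(a) We have $\xi(g)\ne1$. Thus Vassiliev invariants of braids, composed with $\xi$, classify flat braids.*

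*(b) For all sufficiently large $m$, the element $g$ acts nontrivially on $(V_1^{\otimes m})^{\otimes n}$. Hence the $m$-cable of $\xi(g)$ differs from $1$ in $H_{mn}$, and even in its Temperley–Lieb quotient.*

So the cactus relations are the only group relations satisfied by Drinfeld's commutors, already for $\mathfrak{sl}_2$.

**Corollary 2.** *The group $\pi_1(\overline M_{0,n+1}(\mathbb R))$ is residually torsion-free nilpotent. It is therefore bi-orderable, and residually a finite $p$-group for every prime $p$.*

Part (a) is a case of a theorem about mapping class groups. Let $\Sigma$ be a connected oriented surface of finite type with one boundary circle, any number of punctures, and $\chi(\Sigma)<0$. Put $\pi=\pi_1(\Sigma,*)$ with $*\in\partial\Sigma$. The mapping class group $\mathrm{Mod}(\Sigma)$ fixes the boundary pointwise and may permute the punctures. It acts faithfully on $\pi$.

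A *curve* is an isotopy class of simple closed curves that does not bound a disc with at most one puncture. The boundary-parallel curve is allowed. Two curves *cross* if their geometric intersection number is positive.

Let $\mathfrak a\subset\mathbb Q\pi$ be the augmentation ideal. The Malcev completion $\widehat\pi$ is the group of group-like elements of $\widehat{\mathbb Q\pi}=\varprojlim\mathbb Q\pi/\mathfrak a^m$. It contains $\pi$ and has unique roots. A Dehn twist $T_c$ acts unipotently on $H_1(\Sigma)$, hence on each $\mathbb Q\pi/\mathfrak a^m$. Therefore
$$T_c^r=\exp(r\log T_c)\in\mathrm{Aut}(\widehat\pi)$$
is defined for all $r\in\mathbb Q$. These automorphisms belong to the theory of generalized Dehn twists of Kawazumi–Kuno and Massuyeau–Turaev; see [KMT]. To my knowledge, the relations among them had not been determined.

Call a sequence of curves $c_1,\dots,c_k$ **reduced** if, whenever $c_i=c_j$ with $i<j$, some $c_l$ with $i<l<j$ crosses $c_j$.

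**Theorem 3.** *If $k\ge1$, the sequence $c_1,\dots,c_k$ is reduced, and $r_1,\dots,r_k\in\mathbb Q\setminus\mathbb Z$, then $T_{c_1}^{r_1}\cdots T_{c_k}^{r_k}$ does not map $\pi$ into $\pi$.*

*Consequently, the subgroup of $\mathrm{Aut}(\widehat\pi)$ generated by $\mathrm{Mod}(\Sigma)$ and all $T_c^r$ is presented by the relations of $\mathrm{Mod}(\Sigma)$ together with*
$$T_c^rT_c^s=T_c^{r+s},\qquad T_c^1=T_c,\qquad fT_c^rf^{-1}=T_{f(c)}^r\quad(f\in\mathrm{Mod}(\Sigma)),$$
$$T_c^rT_d^s=T_d^sT_c^r\quad\text{if $c$ and $d$ do not cross.}$$

### Method and cited theorems

We realize a product of fractional twists by a 3-manifold, in the spirit of Lickorish's description of twists by surgery (compare [KuM]). Its fundamental group is obtained from $\pi$ by repeatedly adjoining roots. The key point, Proposition 6, is that for a reduced sequence we never adjoin a root to a proper power. This lets us apply the following results.

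**(F1)** (Bestvina–Feighn [BF], Kharlampovich–Myasnikov [KM].) An amalgam of two torsion-free word-hyperbolic groups over an infinite cyclic subgroup that is maximal cyclic in one factor is torsion-free and word-hyperbolic.

**(F2)** (Thurston [Th], see [Ka]; Culler [Cu].) Let $N$ be a compact orientable irreducible 3-manifold with nonempty boundary, such that $\pi_1N$ contains no $\mathbb Z^2$. Then the interior of $N$ has a complete hyperbolic metric, and its holonomy lifts to an embedding $\pi_1N\hookrightarrow SL_2(\mathbb C)$.

**(F3)** (Jaikin-Zapirain [JZ, Theorem 1.2].) Let $\Gamma_0$ be a finitely generated free group with pro-$p$ completion $\mathbf F$. For $1\le j\le k$, let $\Gamma_j=\langle\Gamma_{j-1},C_j\rangle$, where $C_j\le\mathbf F$ is finitely generated abelian and $\Gamma_{j-1}\cap C_j$ is maximal abelian in $\Gamma_{j-1}$. Then $\Gamma_j=\Gamma_{j-1}*_{\Gamma_{j-1}\cap C_j}C_j$ for each $j$.

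Theorem 1(b) uses (F1) and (F2). Theorem 3 uses (F1) and (F3). Each implies Theorem 1(a). Standard facts about curves and mapping classes can be found in [FM].

## 2. Adjoining a root

Let $w$ be an element of infinite order in a group $G$, and let $b\ge2$. We call $G'=G*_{w=y^b}\langle y\rangle$ a *root extension of $G$ at $w$*. It contains $G$. A *proper power* is an element $z^m$ with $m\geq2$.

**Lemma 4.**

*(a) Elements of $G$ that are conjugate in $G'$ are conjugate in $G$.*

*(b) If $g\in G$ is a proper power in $G'$, then either $g$ is a proper power in $G$, or $g$ is conjugate in $G$ to a power of $w$.*

*(c) Suppose $m\ge1$, $b\nmid e_i$ and $g_i\in G\setminus\langle w\rangle$. Then $y^{e_1}g_1\cdots y^{e_m}g_m$ is not conjugate into $G$. Also $y^{e_1}g_1y^{-e_1}\notin G$.*

*Proof.* Part (c) is the normal form theorem for amalgams, together with its version for cyclically reduced words.

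(a) Suppose $ugu^{-1}=g'$ with $g,g'\in G$. Choose the conjugator $u=g_0y^{e_1}g_1\cdots y^{e_m}g_m$, with $g_i\in G$, so that $m$ is minimal. Then $b\nmid e_i$ and $g_1,\dots,g_{m-1}\notin\langle w\rangle$. If $m\ge1$, the normal form theorem forces $g_mgg_m^{-1}\in\langle w\rangle$. This element commutes with $y$, so $y^{e_m}$ can be deleted from $u$. This contradicts minimality, so $m=0$.

(b) Let $g=z^m$. Since $g$ fixes a vertex of the Bass–Serre tree, so does $z$. If $z$ is conjugate into $G$, apply (a). Otherwise $z$ is conjugate to some $y^e$. Then $y^{em}$ fixes both the vertex stabilized by $\langle y\rangle$ and a vertex of the other type. It therefore fixes an edge at the first vertex, so $y^{em}\in\langle w\rangle$. Apply (a) again. ∎

## 3. A topological model for fractional twists

In this section we replace the punctures by holes, so that $\Sigma$ is compact.

### One twist

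Let $c$ be a curve with annular neighbourhood $A$. A path from $*$ to $A$ avoiding the interior of $A$ gives a representative $w\in\pi$ of $c$.

Let a loop $\gamma$ run across $A$ exactly $m$ times. Cut it at these crossings, and close up the pieces through $A$ and the chosen path. This writes $\gamma=g_0g_1\cdots g_m$ with $g_i\in\pi$, and
$$T_c^r(\gamma)=g_0\,w^{\varepsilon_1r}g_1\cdots w^{\varepsilon_mr}g_m, \tag{1}$$
where $\varepsilon_i=\pm1$ are the signs of the crossings. For integer $r$, this is the definition of a Dehn twist. Modulo any power of $\mathfrak a$, both sides are polynomial in $r$. So (1) holds for all $r\in\mathbb Q$.

Now let $r=a/b$ in lowest terms, with $b\ge2$. Take two copies $\Sigma^-,\Sigma^+$ of $\Sigma$ and identify them outside the interior of $A$. The two copies $A^\pm$ of $A$ form a torus. Its first homology has a basis $\lambda,\mu$, where $\lambda$ is a boundary circle of $A$ and $\mu=\alpha^+(\alpha^-)^{-1}$. Here $\alpha$ is an arc across $A$, and orientations are chosen so that $T_c(\alpha)=\lambda\alpha$.

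Fill this torus with a solid torus in which $b\mu-a\lambda$ bounds a disc. Call the resulting space $P(c,r)$. The core $y$ of the solid torus satisfies $\lambda=y^b$ and $\mu=y^a$. The space has two properties that we need.

* It is obtained from $\Sigma^-$ by attaching a solid torus along $A^-$. It is equally obtained from $\Sigma^+$ by attaching a solid torus along $A^+$.
* Since $\alpha^+\simeq y^a\alpha^-$, the two copies of a loop $\gamma$ are related by
$$\gamma^+=g_0^-\,y^{\varepsilon_1a}g_1^-\cdots y^{\varepsilon_ma}g_m^- . \tag{2}$$

### A sequence of twists

Fix curves $c_1,\dots,c_k$, where $k\geq1$, with representatives $w_j\in\pi$ as above. Fix fractions $r_j=a_j/b_j$ in lowest terms with $b_j\ge2$. Stack the spaces $P(c_j,r_j)$, identifying the surface $\Sigma^+$ of each with the surface $\Sigma^-$ of the next. The result contains copies $\Sigma_0,\dots,\Sigma_k$ of $\Sigma$, all sharing the base point. Write $\gamma^{(j)}$ for the copy of $\gamma\in\pi$ in $\Sigma_j$.

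For $i\le j$, let $P_{i,j}$ be the part of the stack between $\Sigma_i$ and $\Sigma_j$, and put $G_{i,j}=\pi_1P_{i,j}$. Thus $P_{i,i}=\Sigma_i$ and $G_{i,i}\cong\pi$. The first property above, van Kampen's theorem and induction on the length of the interval give:

* $G_{i,j}$ is a root extension of $G_{i,j-1}$ at $w_j^{(j-1)}$, with root $y_j$;
* $G_{i-1,j}$ is a root extension of $G_{i,j}$ at $w_i^{(i)}$, with root $y_i$.

In particular, all maps induced by inclusions of intervals are injective. The stack can be built upwards or downwards, and we will use both directions.

**Lemma 5.** *Let $u\in\pi$ represent a curve $d$.*

*(a) If $d$ does not cross $c_j$, then $u^{(j)}$ and $u^{(j-1)}$ are conjugate in $G_{j-1,j}$.*

*(b) If $d$ crosses $c_j$ and $i<j$, then $u^{(j)}$ is not conjugate in $G_{i,j}$ to an element of $G_{i,j-1}$.*

*(c) There is $\gamma\in\pi$ with $\gamma^{(k)}\notin G_{0,k-1}$.*

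*Proof.* (a) Isotope $d$ off the annulus around $c_j$. Its two copies then coincide.

(b) Give $\Sigma$ a hyperbolic metric with geodesic boundary, and make $d$ and $c_j$ geodesic. They meet in $m\ge1$ points. The cyclic form of (2) shows that $u^{(j)}$ is conjugate to
$$y_j^{\varepsilon_1a_j}g_1^{(j-1)}\cdots y_j^{\varepsilon_ma_j}g_m^{(j-1)},$$
where the $g_s$ come from the arcs of $d\setminus c_j$. No $g_s$ lies in $\langle w_j\rangle$. Otherwise a lift of its arc would begin and end on the same lift of $c_j$, and two distinct geodesics in the hyperbolic plane would meet twice. Now apply Lemma 4(c).

(c) If $c_k$ is not parallel to the boundary circle containing $*$, then some curve crosses it, and (b) applies. If it is parallel to that circle, then (2) reads $\gamma^{(k)}=y_k^{\pm a_k}\gamma^{(k-1)}y_k^{\mp a_k}$. Take $\gamma\notin\langle w_k\rangle$ and apply Lemma 4(c). ∎

**Proposition 6.** *If $c_1,\dots,c_k$ is reduced, then for each $j$ the element $w_j^{(j-1)}$ is not a proper power in $G_{0,j-1}$.*

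*Proof.* Put $x=w_j^{(j-1)}$. A homotopically nontrivial simple closed curve on an orientable surface is not a proper power. So $x$ is not a proper power in $G_{j-1,j-1}$.

Suppose that $x$ is a proper power in $G_{0,j-1}$. Building downwards, we find $i$ with $1\le i<j$ such that $x$ is a proper power in $G_{i-1,j-1}$ but not in $G_{i,j-1}$. By Lemma 4(b),
$$x\text{ is conjugate in }G_{i,j-1}\text{ to a power of }w_i^{(i)}. \tag{3}$$

Suppose first that some $c_l$ with $i<l<j$ crosses $c_j$, and take the largest such $l$. By Lemma 5(a), $x$ is conjugate to $w_j^{(l)}$ in $G_{i,j-1}$. Both $w_j^{(l)}$ and $w_i^{(i)}$ lie in $G_{i,l}$. Building upwards from $G_{i,l}$ and using Lemma 4(a) repeatedly, (3) shows that $w_j^{(l)}$ is conjugate in $G_{i,l}$ to a power of $w_i^{(i)}$. But $w_i^{(i)}\in G_{i,l-1}$, which contradicts Lemma 5(b).

Hence no $c_l$ with $i<l<j$ crosses $c_j$. By Lemma 5(a), $x$ is conjugate to $w_j^{(i)}$ in $G_{i,j-1}$. By (3) and Lemma 4(a), $w_j$ is conjugate in $\pi$ to a power of $w_i$. The exponent must be $\pm1$. Homotopic simple closed curves are isotopic, so $c_j=c_i$. This contradicts reducedness. ∎

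**Corollary 7.** *Suppose $c_1,\dots,c_k$ is reduced.*

*(a) Each $\langle w_j^{(j-1)}\rangle$ is a maximal abelian subgroup of $G_{0,j-1}$.*

*(b) The group $G_{0,k}$ embeds in $SL_2(\mathbb C)$.*

*Proof.* Assume inductively that $G_{0,j-1}$ is torsion-free and word-hyperbolic. Centralizers of its nontrivial elements are then infinite cyclic. By Proposition 6, $w_j^{(j-1)}$ generates its own centralizer. This gives (a), and (F1) shows that $G_{0,j}$ is again torsion-free and word-hyperbolic. In particular, $G_{0,k}$ contains no $\mathbb Z^2$.

For (b), put $N_j=(\Sigma\times[-1,0])\cup P_{0,j}$, identifying $\Sigma\times\{0\}$ with $\Sigma_0$. The space $N_0$ is a handlebody. Suppose $N_{j-1}$ is a compact orientable irreducible 3-manifold with $\Sigma_{j-1}$ in its boundary. Then $N_j$ is obtained by gluing on a solid torus along a boundary annulus that is $\pi_1$-injective on both sides. So $N_j$ is also a compact orientable irreducible 3-manifold, and its boundary contains $\Sigma_j$. Since $\pi_1N_k=G_{0,k}$, (F2) applies. ∎

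## 4. Proof of Theorem 3

Define $\iota:G_{0,k}\to\widehat\pi$ by $\iota(\gamma^{(0)})=\gamma$ and, successively, $\iota(y_j)=\iota(w_j^{(j-1)})^{1/b_j}$. Put $\theta_j=T_{c_1}^{r_1}\circ\cdots\circ T_{c_j}^{r_j}$. We claim that
$$\iota(\gamma^{(j)})=\theta_j(\gamma)\qquad(\gamma\in\pi). \tag{4}$$
If this holds for $j-1$, then $\iota(y_j)=\theta_{j-1}(w_j^{1/b_j})$. Applying $\iota$ to (2) and $\theta_{j-1}$ to (1) then gives the same expression. This proves (4) by induction.

Next we show that $\iota$ is injective. Choose a free basis $x_1,x_2,\dots$ of $\pi$. Identify $\widehat{\mathbb Q\pi}$ with the ring of noncommutative power series $\mathbb Q\langle\!\langle X\rangle\!\rangle$ by $x_i=1+X_i$. Let $b=b_1\cdots b_k$. The binomial series with exponent $1/b_j$ has coefficients in $\mathbb Z[1/b]$. So $\iota$ takes values in $\mathbb Z[1/b]\langle\!\langle X\rangle\!\rangle$.

Reduce modulo a prime $p\nmid b$. We get a homomorphism $\iota_p$ to the pro-$p$ group $1+(X)\subset\mathbb F_p\langle\!\langle X\rangle\!\rangle$. By the Magnus–Lazard theorem, the closure of $\pi$ in this group is its pro-$p$ completion $\mathbf F$. In any pro-$p$ group, $b_j$-th roots exist and are unique. Hence $\iota_p$ takes values in $\mathbf F$.

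Put $\Gamma_j=\iota_p(G_{0,j})$ and $C_j=\langle\iota_p(y_j)\rangle$. Assume inductively that $\iota_p$ is injective on $G_{0,j-1}$. The abelian group $\Gamma_{j-1}\cap C_j$ contains $\langle\iota_p(w_j^{(j-1)})\rangle$, which is maximal abelian in $\Gamma_{j-1}$ by Corollary 7(a). So the two groups are equal. Now (F3) says that $\iota_p$ is injective on $G_{0,j}$. Thus $\iota_p$, and hence $\iota$, is injective.

Take $\gamma$ as in Lemma 5(c). Then $\gamma^{(k)}\notin G_{0,0}$, so (4) gives $\theta_k(\gamma)\notin\pi$. This proves the first assertion.

The listed relations follow directly from the definition of $T_c^r$. Using them, rewrite any word in the form $T_{c_1}^{r_1}\cdots T_{c_k}^{r_k}f$, with $f\in\mathrm{Mod}(\Sigma)$ and $k$ minimal. No $r_j$ is an integer, since such a factor could be moved to the right and absorbed into $f$. The sequence of curves is reduced, since otherwise two factors could be merged. If the word is trivial in $\mathrm{Aut}(\widehat\pi)$, the first assertion forces $k=0$. Then $f$ acts trivially on $\pi$, so $f=1$. ∎

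## 5. The cactus group

From now on $\Sigma$ is a disc with $n$ punctures on a line, so $\mathrm{Mod}(\Sigma)=B_n$. If $c_I$ is the round curve enclosing the punctures in $I$, then $\Delta_I^2=T_{c_I}$.

Pure braids act trivially on $H_1(\Sigma)$, so $\mathfrak j^m$ annihilates $\mathbb Q\pi/\mathfrak a^m$. Thus $\widehat{\mathbb QB_n}$ acts on $\widehat{\mathbb Q\pi}$. The binomial series $T_c^{r}\in\widehat{\mathbb QB_n}$ acts as the automorphism of the same name.

**Lemma 8.** *If $1\ne g\in J_n$, then*
$$\xi(g)=T_{c_1}^{-1/2}\cdots T_{c_k}^{-1/2}f \tag{5}$$
*for a reduced sequence with $k\ge1$ and a braid $f$ with the same permutation as $g$.*

*Proof.* Let $g=s_{I_1}\cdots s_{I_k}$ be a shortest word. Put $f_j=\Delta_{I_1}\cdots\Delta_{I_j}$ and $c_j=f_{j-1}(c_{I_j})$. Then (5) holds with $f=f_k$.

Following Mostovoy [Mo], label the $j$-th letter by the set of strands it involves. This is the set
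$$L_j=\bar f_{j-1}(I_j)=\bar f_j(I_j)$$
of punctures enclosed by $c_j$, where a bar denotes the underlying permutation.

Suppose two consecutive labels $L_{j-1},L_j$ are nested or disjoint. Applying $\bar f_{j-1}^{-1}$ shows that $I_{j-1},I_j$ are also nested or disjoint. A defining relation then rewrites these two letters. This exchanges their labels and leaves all other labels unchanged. If the two labels are equal, then the two letters are equal and cancel.

Now suppose that $c_i=c_j$ with $i<j$, and that no intermediate $c_l$ crosses $c_j$. Then $L_i=L_j$, and every intermediate label is nested with or disjoint from $L_j$. We can therefore move the $j$-th letter next to the $i$-th and cancel both. This contradicts minimality. ∎

**Proof of Theorem 1(a).** By Lemma 8 and Theorem 3, the action of $\xi(g)$ does not preserve $\pi$. So $\xi(g)\ne1$. ∎

**Proof of Corollary 2.** The image of $PJ_n$ in $\mathbb QB_n/\mathfrak j^m$ lies in $1+\mathfrak j/\mathfrak j^m$, which is a torsion-free nilpotent group. By Theorem 1(a), these quotients separate the elements of $PJ_n$. The remaining statements are standard properties of finitely generated residually torsion-free nilpotent groups. ∎

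## 6. The classical limit

Let $K=\mathbb Q[[t_1,\dots,t_{3n}]]$, with maximal ideal $\mathfrak m$, and let $x_1,\dots,x_n$ be a free basis of $\pi$. Call $\rho:\pi\to SL_2(K)$ *generic* if
$$\rho(x_i)\equiv1+A_i\pmod{\mathfrak m^2},$$
where the $A_i$ are traceless matrices whose $3n$ coordinates are linearly independent linear forms in the $t$'s. Such a $\rho$ extends continuously to $\widehat{\mathbb Q\pi}\to\mathrm{Mat}_2(K)$.

**Proposition 9.** *If $\rho$ is generic and $1\ne g\in J_n$, then $\rho\circ\xi(g)\ne\rho$.*

*Proof.* We first show that $\xi(g)$ acts on representations by a rational map. For $x\in SL_2$, the Cayley–Hamilton theorem gives $(1+x)^2=(2+\operatorname{tr}x)\,x$. So if $x\equiv1\pmod{\mathfrak m}$, then $x^{1/2}$ is a scalar multiple of $1+x$.

Every curve in a punctured disc separates, so $\sum\varepsilon_i=0$ in (1). Scalar factors in a square root of $w$ therefore cancel from (1).

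Let $Y=\mathrm{Hom}(\pi,SL_2)=SL_2^n$, a smooth irreducible variety over $\mathbb Q$. On the open set where $\operatorname{tr}\eta(w)\neq-2$, define a morphism $\tau_c$ to $Y$ by
$$\tau_c(\eta)(\gamma)=\eta(g_0)\,(1+\eta(w))^{-\varepsilon_1}\,\eta(g_1)\cdots(1+\eta(w))^{-\varepsilon_m}\,\eta(g_m)$$
for $\gamma=x_1,\dots,x_n$. By (1), $\tau_c(\eta)=\eta\circ T_c^{-1/2}$ for every $\eta\in Y(K)$ that is trivial modulo $\mathfrak m$.

Write $\xi(g)$ as in (5), and put
$$\Phi(\eta)=\big(\tau_{c_k}\cdots\tau_{c_1}(\eta)\big)\circ f .$$
This is a morphism on the Zariski open set $\Omega\subset Y$ where all $k$ steps are defined. The set $\Omega$ contains the trivial representation, and $\Phi(\rho)=\rho\circ\xi(g)$.

Suppose $\Phi(\rho)=\rho$. By the formal inverse function theorem, $\rho$ identifies $K$ with the completed local ring of $Y$ at the trivial representation. The local ring embeds in its completion. So $\Phi$ is the identity on all of $\Omega$.

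Now form the groups $G_{i,j}$ for the reduced sequence $c_1,\dots,c_k$, with all $r_j=-1/2$. Corollary 7(b) gives an embedding $\eta:G_{0,k}\hookrightarrow SL_2(\mathbb C)$. Define $\eta_j\in Y(\mathbb C)$ by $\eta_j(\gamma)=\eta(\gamma^{(j)})$.

The matrix $z=\eta(y_j)$ has infinite order, so $\operatorname{tr}z\ne0$. Therefore
$$1+\eta_{j-1}(w_j)=1+z^2=(\operatorname{tr}z)\,z$$
is a nonzero multiple of $z$. By (2), $\tau_{c_j}(\eta_{j-1})$ is defined and equals $\eta_j$.

Hence $\eta_0\in\Omega$, and $\eta_0=\Phi(\eta_0)=\eta_k\circ f$. Since $\eta$ is injective, $f(\gamma)^{(k)}=\gamma^{(0)}$ for all $\gamma\in\pi$. This contradicts Lemma 5(c). ∎

## 7. Proof of Theorem 1(b)

Let $U=U_\hbar(\mathfrak{sl}_2)$ over $\mathbb Q[[\hbar]]$, with relations
$$[H,E]=2E,\qquad[H,F]=-2F,\qquad[E,F]=\frac{v^H-v^{-H}}{v-v^{-1}} .$$
Its universal $R$-matrix is
$$R=v^{H\otimes H/2}\big(1+(v-v^{-1})E\otimes F+\cdots\big),$$
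where the omitted terms are multiples of $E^s\otimes F^s$ with $s\ge2$. Tensor products are completed $\hbar$-adically. The rule $\sigma_i\mapsto(i,i+1)R_{i,i+1}$ sends pure braids to elements congruent to $1$ modulo $\hbar$. It therefore defines a homomorphism
$$Z:\widehat{\mathbb QB_n}\to U^{\otimes n}\rtimes S_n .$$

If $g\notin PJ_n$, then modulo $\hbar$ it acts by a nontrivial permutation of tensor factors. So in Steps 1–3 we assume $1\ne g\in PJ_n$.

**Step 1: add a strand.** By the Birman exact sequence, $\pi$ is isomorphic to the kernel of the map $PB_{n+1}\to PB_n$ of pure braid groups that forgets the last strand. Under this isomorphism, conjugation by $PB_n$ is the usual action on $\pi$. The kernel has the free basis
$$x_i=\sigma_n\cdots\sigma_{i+1}\,\sigma_i^2\,\sigma_{i+1}^{-1}\cdots\sigma_n^{-1}\qquad(1\le i\le n).$$
Colour the last strand by $V_1$. We obtain a homomorphism
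$$\psi:\widehat{\mathbb Q\pi}\to\mathrm{Mat}_2(U^{\otimes n})$$
that sends $\mathfrak a^m$ into the matrices divisible by $\hbar^m$.

For $\beta\in PB_n$, $x\in\widehat{\mathbb Q\pi}$ and integer $r$, we have
$$\psi(\beta^r(x))=Z(\beta)^r\,\psi(x)\,Z(\beta)^{-r}.$$
Modulo any power of $\hbar$, both sides are polynomial in $r$. So the identity holds for rational $r$. All braids in (5) are pure, and therefore
$$\psi(\xi(g)(x))=Z(\xi(g))\,\psi(x)\,Z(\xi(g))^{-1}. \tag{6}$$

**Step 2: take symbols.** We use Drinfeld's semiclassical subalgebra [D1]. The ordered monomials in $F_i,H_i,E_i$, for $1\le i\le n$, form a topological basis of $U^{\otimes n}$. Let $U'$ consist of the series $\sum_m\hbar^mu_m$ in which $u_m$ is a rational combination of ordered monomials of degree at most $m$. Define
$$\mathrm{sym}:U'\to K=\mathbb Q[[F_i,H_i,E_i]],\qquad \sum_m\hbar^mu_m\mapsto\sum_m(\text{degree-$m$ part of }u_m),$$
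where the variables of $K$ commute.

The commutators of the elements $\hbar F_i,\hbar H_i,\hbar E_i$ lie in $\hbar U'$. For example,
$$[\hbar E,\hbar F]=\hbar\cdot\frac{\hbar}{v-v^{-1}}\big(e^{\hbar H}-e^{-\hbar H}\big).$$
Reordering monomials therefore shows that $U'$ is a closed subalgebra and that $\mathrm{sym}$ is a ring homomorphism. It is continuous, because it maps $U'\cap\hbar^mU^{\otimes n}$ into $\mathfrak m^m$.

On $V_1$ we have $E^2=F^2=0$. So $R_{i,n+1}$ and $R_{n+1,i}$ become invertible matrices over $U'$, with symbols
$$\begin{pmatrix}e^{H_i/2}&0\\2E_ie^{-H_i/2}&e^{-H_i/2}\end{pmatrix},\qquad
\begin{pmatrix}e^{H_i/2}&2F_ie^{H_i/2}\\0&e^{-H_i/2}\end{pmatrix}.$$
Both have determinant $1$ and are congruent to $1$ modulo $\mathfrak m$.

Every crossing of $x_i$ involves the last strand. Thus $\psi(x_i)$ is the conjugate of $R_{n+1,i}R_{i,n+1}$ by a product of such matrices and their inverses. It follows that $\psi$ takes values in $\mathrm{Mat}_2(U')$, and that $\rho=\mathrm{sym}\circ\psi$ maps $\pi$ to $SL_2(K)$ with
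$$\rho(x_i)\equiv1+\begin{pmatrix}H_i&2F_i\\2E_i&-H_i\end{pmatrix}\pmod{\mathfrak m^2}.$$
So $\rho$ is generic. If $Z(\xi(g))=1$, then (6) would give $\rho\circ\xi(g)=\rho$, contradicting Proposition 9. Hence $Z(\xi(g))\ne1$.

**Step 3: pass to modules.** Write $Z(\xi(g))=1+\hbar^su+O(\hbar^{s+1})$, with $0\ne u\in U(\mathfrak{sl}_2)^{\otimes n}$.

A nonzero element of $U(\mathfrak{sl}_2)$ annihilates only finitely many finite-dimensional simple modules. Indeed, every nonzero two-sided ideal contains a nonzero polynomial in the Casimir element. So the simple modules of even highest weight are jointly faithful, and so are those of odd highest weight.

Consequently $g$ acts nontrivially on some $V_{d_1}\otimes\cdots\otimes V_{d_n}$ with all $d_i$ even, and also on one with all $d_i$ odd. The module $V_1^{\otimes m}$ contains $V_d$ as a summand whenever $d\le m$ and $d\equiv m\pmod2$. Thus $g$ acts nontrivially on $(V_1^{\otimes m})^{\otimes n}$ for all large $m$.

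**Step 4: cables.** A braid acts on $(V_1^{\otimes m})^{\otimes n}$ as its $m$-cable acts on $V_1^{\otimes mn}$. After each positive crossing is rescaled by $v^{1/2}$, the latter action factors through $H_{mn}$ and its Temperley–Lieb quotient. This rescaling cancels in $(\Delta_I^2)^{-1/2}\Delta_I$. So the $m$-cable of $\xi(g)$ is nontrivial in both algebras. ∎

## 8. Scope

Theorem 1 classifies braid-like diagrams. It makes no claim that the polynomial $B$ of [CTY] classifies closed plane curves. The cabling number $m$ depends on $g$, and I do not know whether $J_n\to H_n^\times$ is injective without cabling.

## References

[BCL] P. Bellingeri, H. Chemin, V. Lebed, *Cactus groups, twin groups, and right-angled Artin groups*, J. Algebraic Combin. 59 (2024), 153–178.

[BF] M. Bestvina, M. Feighn, *A combination theorem for negatively curved groups*, J. Differential Geom. 35 (1992), 85–101.

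[BN] D. Bar-Natan, *Vassiliev and quantum invariants of braids*, arXiv:q-alg/9607001.

[CTY] Z. Cheng, Y. Tian, T. Yuan, *A polynomial invariant of planar curves*, arXiv:2609.23638.

[Cu] M. Culler, *Lifting representations to covering groups*, Adv. Math. 59 (1986), 64–70.

[D1] V. Drinfeld, *Quantum groups*, Proc. ICM (Berkeley, 1986), 798–820.

[D2] V. Drinfeld, *Quasi-Hopf algebras*, Leningrad Math. J. 1 (1990), 1419–1457.

[DJS] M. Davis, T. Januszkiewicz, R. Scott, *Fundamental groups of blow-ups*, Adv. Math. 177 (2003), 115–179.

[EHKR] P. Etingof, A. Henriques, J. Kamnitzer, E. Rains, *The cohomology ring of the real locus of the moduli space of stable curves of genus 0 with marked points*, Ann. of Math. 171 (2010), 731–777.

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[HK] A. Henriques, J. Kamnitzer, *Crystals and coboundary categories*, Duke Math. J. 132 (2006), 191–216.

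[JZ] A. Jaikin-Zapirain, *Free $\mathbb Q$-groups are residually torsion-free nilpotent*, Ann. Sci. Éc. Norm. Supér. 57 (2024); arXiv:2212.00402.

[Ka] M. Kapovich, *Hyperbolic Manifolds and Discrete Groups*, Birkhäuser, 2001.

[KM] O. Kharlampovich, A. Myasnikov, *Hyperbolic groups and free constructions*, Trans. Amer. Math. Soc. 350 (1998), 571–613.

[KMT] Y. Kuno, G. Massuyeau, S. Tsuji, *Generalized Dehn twists in low-dimensional topology*, arXiv:1909.09496.

[KuM] Y. Kuno, G. Massuyeau, *Generalized Dehn twists on surfaces and homology cylinders*, arXiv:1902.02592.

[KW] A. Khoroshkin, T. Willwacher, *Real moduli space of stable rational curves revisited*, arXiv:1905.04499.

[Mo] J. Mostovoy, *The pure cactus group is residually nilpotent*, Arch. Math. 113 (2019), 229–235.

[Th] W. Thurston, *Three-dimensional manifolds, Kleinian groups and hyperbolic geometry*, Bull. Amer. Math. Soc. 6 (1982), 357–381.
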